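\documentclass[10pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfU}{\mathsf{U}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Lower bounds for goodness-of-fit testing under unrestricted interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
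\maketitle

\begin{abstract}
We prove lower bounds for Gaussian mean testing and uniformity testing when the data are split among players who may interact without restriction. Up to absolute constants, they determine the minimax separation for Gaussian mean testing under a communication budget and the sample complexity of locally private uniformity testing. They also answer two questions of \cite{dgkr}: the communication lower bound for uniformity testing holds without the one-pass assumption, and, up to logarithmic factors, $q$ passes over a stream are worth no more than a $q$-fold increase in memory. The proof carries the Gaussian interpolation of \cite{leema} over to the law of the transcript, where the derivative of each divergence is governed by the posterior mean of one quadratic statistic.
\end{abstract}

\section{Introduction}

We prove lower bounds for two goodness-of-fit problems under constraints on communication, memory, or privacy, allowing each observation to be consulted many times. In \emph{Gaussian mean testing}, the observations are i.i.d.\ $\calN_d(\theta,I_d)$, and one tests $\theta=0$ against $\|\theta\|_2\ge\rho$. In \emph{uniformity testing}, they are i.i.d.\ from a distribution $\sfP$ on $[k]$, and one tests $\sfP=\sfU_k$ against $\|\sfP-\sfU_k\|_1\ge\eps$, where $\sfU_k$ is uniform. A test \emph{succeeds} if it errs with probability at most $1/3$ under the null and under every alternative.

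In a \emph{blackboard protocol}, the observations are divided among $m$ players. At each step, the board and the public coins determine either the verdict or the next speaker. The speaker appends one bit, computed from her own data, the board, and the public and private coins. A player may speak any number of times. The \emph{transcript} $\Pi$ is the final content of the board, and the \emph{cost} is its maximal length, assumed finite. The protocol is \emph{$\alpha$-locally private} if, for every value of the public coins, changing one player's data changes the probability of each transcript by a factor of at most $e^\alpha$.

A \emph{streaming algorithm} with $q$ passes and memory $S$ reads the same $n$ observations $q$ times in the same order. Its state has $S$ bits and is updated by an arbitrary function of the state, the current observation, the position, the pass number, and a free random string. The verdict depends on the final state and the random string.

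\begin{thm}\label{thm:main}
There are absolute constants $c,\eps_0>0$ such that the following hold for all $d\ge1$, $k\ge3$, and $0<\eps\le\eps_0$.
\begin{enumerate}[label=(\roman*)]
\item If a blackboard protocol of cost $B$, with $m$ players holding one observation each, succeeds at Gaussian mean testing, then
\begin{equation}\label{eq:gauss}
\rho^2\ge c\min\left\{\frac{d}{\sqrt{\bar m\bar B}},\ \sqrt{\frac d{\bar m}}\right\},\qquad \bar m:=\min\{m,B\},\quad \bar B:=\min\{B,md\}.
\end{equation}
\item If a blackboard protocol of cost $B$, with any number of players holding $\ell\le k$ observations each, succeeds at uniformity testing, then
\begin{equation}\label{eq:comm}
B\ge c\min\left\{\frac{\log(ek/\ell)}{\eps^2}\sqrt{\frac{k}{\ell\log k}},\ \frac{k}{\ell^2\eps^4}\right\}.
\end{equation}
\item If a streaming algorithm with $n$ observations, $q$ passes, and memory $S\ge\log_2(k/\eps)$ succeeds at uniformity testing, then
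\begin{equation}\label{eq:stream}
n\ge c\min\left\{\frac{k}{\eps^2\sqrt{qS}},\ \frac{k}{\eps^4\,qS\,\log k\,\log\log k}\right\}.
\end{equation}
\item If an $\alpha$-locally private blackboard protocol, with $0<\alpha\le1$ and $m$ players holding one observation each, succeeds at uniformity testing, then
\begin{equation}\label{eq:ldp}
m\ge \frac{c\,k}{\alpha^2\eps^2}.
\end{equation}
\end{enumerate}
\end{thm}

\noindent None of the bounds for protocols depends on the number of rounds or on the order in which the players speak.

\begin{rmk}[Sharpness of the lower bounds]\label{rmk:sharp}
Theorem \ref{thm:main} can be compared with the following known upper bounds, none of which is used in its proof.
\begin{itemize}
\item Szab\'o, Vuursteen and van Zanten \cite{svz} give a one-round public-coin protocol with $b\le d$ bits per player that succeeds when $\rho^2\ge C\min\{d/(m\sqrt b),\sqrt{d/m}\}$. Running it with $\bar m$ players and $b=\lfloor\bar B/\bar m\rfloor$ shows that \eqref{eq:gauss} is sharp for all $(m,B,d)$.
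\item For $\ell\le k^{0.99}$, the first term in \eqref{eq:comm} has order $\eps^{-2}\sqrt{(k/\ell)\log k}$. The two protocols of \cite{dgkr} cost $O(\eps^{-2}\sqrt{(k/\ell)\log k})$ and $O(k\log k/(\ell^2\eps^4))$ bits. In the parameter ranges where they apply, they match the first term up to a constant and the second up to a logarithm.
\item The one-pass testers of \cite{dgkr,cy} use $k/(\eps^4S)$ and $k/(\eps^2\sqrt S)$ observations, up to logarithmic factors and in their respective ranges. Thus \eqref{eq:stream} is the one-pass tradeoff with $S$ replaced by $qS$. We do not determine its exact logarithmic factors.
\item A one-round public-coin protocol attains \eqref{eq:ldp} up to a constant \cite{acft}.
\end{itemize}
\end{rmk}

Parts (ii) and (iii) address questions left open by Diakonikolas, Gouleakis, Kane and Rao \cite{dgkr}. Their communication lower bounds assume that the protocol never returns to an earlier player, and their streaming lower bounds allow a single pass. They asked what happens without these assumptions. For general protocols, counting the observations that must be touched gives only $B\gtrsim\sqrt k/(\ell\eps^2)$, which falls short of their upper bound by a factor $\sqrt{\ell\log k}$. A multi-pass tradeoff was obtained by Dinur \cite{dinur} for the related task of distinguishing sampling with and without replacement.

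The rate in part (i) was established for one-round protocols by \cite{svz}, following \cite{act}. The rate in part (iv) was established for sequential protocols, in which each player speaks once, by \cite{ajm,bb,aclst}. To our knowledge, neither was known for blackboard protocols. The extension is not automatic, since full interaction can reduce the sample complexity of a locally private task exponentially \cite{jmr}. For \emph{estimation}, blackboard lower bounds are available from distributed data processing and Fisher information inequalities \cite{bgmnw,bho}. Testing against a symmetric mixture of alternatives is a second-order problem, because the first-order terms cancel, and it needs a different inequality.

\section{Proof of Theorem \ref{thm:main}}

The proof starts from an idea of Lee and Ma \cite{leema}. They compare divergences between Gaussian location mixtures by scaling the mixing vector up from zero, expressing all the derivatives through the same posterior means, and bounding those means uniformly along the path. We run this interpolation on the law of the transcript. Its derivative is the posterior mean of a quadratic statistic, and we may bound this mean after conditioning on the parameter. The players' data are then independent, and remain so given the transcript, however the players interact.

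Throughout, $c$ and $C$ denote positive absolute constants whose values may change. Logarithms and mutual information are in natural units, and $\sfH^2(p,p')=\sum(\sqrt p-\sqrt{p'})^2$, so that $\TV\le\sfH$.

\subsection{Interpolation between the null and a mixture of alternatives}

We use three families $\{\bbP_\theta\}$ for the joint law of the data. In each, $\theta=0$ is the null, and $L_\theta$ denotes the joint density.
\begin{itemize}
\item \emph{Gaussian model.} Here $\theta\in\R^d$, and player $j$ holds $X_j\sim\calN_d(\theta,I_d)$.
\item \emph{Poisson model.} Here $d=k$ and $\theta\in[-\frac12,\frac12]^d$. Player $j$ holds independent Poisson counts $Y_{ji}$ with means $\mu_i:=\nu(1+\theta_i)$, where $\nu>0$. Given their total, these are the counts of an i.i.d.\ sample from $\sfP_\theta(i)\propto1+\theta_i$.
\item \emph{Paired model} \cite{paninski}. Here $d=\lfloor k/2\rfloor$ and $\theta\in[-\frac12,\frac12]^d$. Player $j$ holds $X_j\sim\sfP_\theta$, where $\sfP_\theta(2i-1)=(1+\theta_i)/k$ and $\sfP_\theta(2i)=(1-\theta_i)/k$. If $k$ is odd, the last symbol has mass $1/k$.
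\end{itemize}
Put $\vartheta(s,x):=x$ in the Gaussian model. In the other two, put $\vartheta(s,x):=\frac12e^{(s-1)/2}\sin x$ and restrict to $s\le1$. With $G\sim\calN_d(0,I_d)$, define
\[
\Theta_{s,i}:=\vartheta(s,\sqrt s\,G_i),\qquad \sigma_{s,i}:=\partial_x\vartheta(s,\sqrt s\,G_i)\in[-1,1].
\]
Let $\Pi$ be any finite-valued, possibly randomized, function of the data. We write $p_s$ for its law when the data are drawn from $\bbP_{\Theta_s}$, so that $p_0$ is its null law.

\paragraph{Divergence derivatives.}
The statistic that drives the interpolation, and its posterior mean, are
\begin{equation}\label{eq:T}
T_{\theta,\sigma}:=\frac12\sum_{i=1}^d\sigma_i^2\,\frac{\partial_{\theta_i}^2L_\theta}{L_\theta},\qquad \Delta_s(\tau):=\E\left[T_{\Theta_s,\sigma_s}\mid\Pi=\tau\right].
\end{equation}
For $r\in\{1,2\}$, set
\[
K_r:=\sup_{\theta,\sigma}\left\|\E_\theta[T_{\theta,\sigma}\mid\Pi]\right\|_{L^r(\bbP_\theta)},
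\]
where the supremum runs over the possible values of $(\Theta_s,\sigma_s)$. We stop the interpolation at $s_*:=1200\rho^2/d$ in the Gaussian model, and at $s_*:=(2250\,\eps)^2$ in the other two. We take $\eps_0:=1/6750$, so that $s_*\le1/9$ in the latter case. The next lemma is proved in Appendix \ref{app:interp}.

\begin{lemma}[Interpolation]\label{lem:interp}
In each of the three models, $\partial_sp_s(\tau)=p_s(\tau)\Delta_s(\tau)$, and
\begin{equation}\label{eq:speed}
\TV(p_s,p_0)\le\frac s2K_1,\qquad \sfH(p_s,p_0)\le\frac s2K_2.
\end{equation}
Moreover, $\Theta_{s_*}$ belongs to the alternative with probability at least $19/20$.
\end{lemma}

Suppose a test rejects with probability at most $1/3$ under the null, and at least $\frac23\cdot\frac{19}{20}$ under each alternative. The extra factor leaves room for the simulations below. Its rejection probabilities at $s_*$ and at $0$ then differ by at least $\frac23(\frac{19}{20})^2-\frac13>\frac14$. By averaging, we can fix its coins and keep a difference of at least $1/4$. We fix all the coins in parts (i)--(iii), and only the public ones in part (iv). If the verdict is a function of $\Pi$, then \eqref{eq:speed} gives
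\begin{equation}\label{eq:necessary}
s_*K_1\ge\tfrac12,\qquad s_*K_2\ge\tfrac12.
\end{equation}
It remains to bound $K_1$ or $K_2$. From now on, $(\theta,\sigma)$ is fixed and expectations are taken under $\bbP_\theta$.

\paragraph{The quadratic statistic.}
In the Gaussian and Poisson models,
\begin{equation}\label{eq:QR}
T_{\theta,\sigma}=Q+R,\qquad Q:=\sum_{j<j'}Z_j^\top WZ_{j'},\qquad R:=\frac12\sum_{j,i}w_iR_{ji},\qquad W:=\operatorname{diag}(w_i).
\end{equation}
In the Gaussian model, $Z_j=X_j-\theta$, $w_i=1$, and $R_{ji}=Z_{ji}^2-1$. In the Poisson model, we set $Z_{ji}=(Y_{ji}-\mu_i)/\sqrt{\mu_i}$, and differentiation gives
\[
\frac{\partial_{\theta_i}^2L_\theta}{L_\theta}=\frac{\nu^2}{\mu_i}\bigg\{\Big(\sum_jZ_{ji}\Big)^2-\sum_j\frac{Y_{ji}}{\mu_i}\bigg\}.
\]
Thus $w_i=\sigma_i^2\nu^2/\mu_i\in[0,2\nu]$ and $R_{ji}=Z_{ji}^2-1-Z_{ji}/\sqrt{\mu_i}$. In both models, the $R_{ji}$ are independent, centered, and of variance $2$. For the Poisson model, this follows from $\E Z_{ji}^3=\mu_i^{-1/2}$ and $\E Z_{ji}^4=3+1/\mu_i$. Consequently,
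\begin{equation}\label{eq:moments}
\E Q=0,\qquad \E Q^2=\binom m2\tr W^2,\qquad \E R^2=\frac m2\tr W^2.
\end{equation}

\paragraph{Conditioning on a transcript.}
Once the public coins are fixed, the probability of a partial transcript given the data is a product with one factor for each player. The players' data are therefore independent given the board at any step. For a deterministic protocol of cost $B$, the event $\{\Pi=\tau\}$ is a product set $\prod_jA_j(\tau)$, and hence
\begin{equation}\label{eq:info}
\sum_jI(Z_j;\Pi)=\sum_j\E\log\frac1{\bbP_\theta(A_j(\Pi))}=H(\Pi)\le B\log2.
\end{equation}

Let $u_j:=\E[Z_j\mid\Pi]$ and $\Sigma_j:=\Cov(Z_j\mid\Pi)$. Given $\Pi$, expand $Q$ in the independent centered vectors $Z_j-u_j$. The bilinear terms are uncorrelated with one another and with the linear terms, so
\[
\Var(Q\mid\Pi)\ge\sum_{j<j'}\tr(W\Sigma_jW\Sigma_{j'}).
\]
The law of total variance and \eqref{eq:moments} now yield
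\begin{equation}\label{eq:deficit}
\E\big(\E[Q\mid\Pi]\big)^2\le\sum_{j<j'}\calD_{jj'},\qquad \calD_{jj'}:=\tr W^2-\E\tr(W\Sigma_jW\Sigma_{j'}).
\end{equation}

Finally, a protocol of cost $B$ can be assumed to have at most $B$ players. Whenever it calls on someone who has not yet spoken, assign that role to the next unused player. The data of unused players are i.i.d.\ and independent of the board, so the law of the transcript is unchanged under every hypothesis.

\subsection{Proof of the bound for Gaussian mean testing}

We may assume that there are $\bar m$ players. Here $W=I_d$, and each $\Sigma_j$ is positive definite because the conditional law of $Z_j$ has a density. The eigenvalues of $\Sigma_j\Sigma_{j'}$ are therefore positive. Applying $1-x\le-\log x$ to each of them gives
\[
d-\tr(\Sigma_j\Sigma_{j'})\le-\log\det\Sigma_j-\log\det\Sigma_{j'}.
\]
The Gaussian law maximizes the differential entropy $h$ for a given covariance, so
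\[
I(Z_j;\Pi)=h(Z_j)-h(Z_j\mid\Pi)\ge-\tfrac12\E\log\det\Sigma_j.
\]
Combining these inequalities with \eqref{eq:info} and \eqref{eq:deficit}, we obtain
\begin{equation}\label{eq:logdet}
\E\big(\E[Q\mid\Pi]\big)^2\le2(\bar m-1)\sum_jI(Z_j;\Pi)\le2(\bar m-1)B\log2.
\end{equation}
The left-hand side is also at most $\E Q^2\le\bar m^2d/2$, and hence at most $2\bar m\bar B$. By \eqref{eq:QR} and \eqref{eq:moments},
\[
K_2\le\sqrt{2\bar m\bar B}+\sqrt{\bar md/2}.
\]
Since \eqref{eq:necessary} says that $\rho^2\ge d/(2400K_2)$, this proves \eqref{eq:gauss}.

\subsection{Proof of the communication bound for uniformity testing}

For discrete data, a few bits can make a posterior covariance singular, so the determinant argument is unavailable. The following lemma replaces it, and its proof is given in Appendix \ref{app:poisson}. Write $\Lambda(x):=1+\max\{\log x,0\}$ and
\begin{equation}\label{eq:Gamma}
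\Gamma(\nu,m):=1+\frac{\log k}{\nu\,\Lambda(1/\nu)\,\Lambda(\min\{m,1/\nu\})}.
\end{equation}

\begin{lemma}[Posterior covariances of Poisson data]\label{lem:poisson}
Consider the Poisson model with $\nu\ge1/k$ and $m\ge2$, and let $W$ be any diagonal matrix with entries in $[0,\bar w]$. Suppose that $\Pi$ is the transcript of a deterministic blackboard protocol, or that $m=2$ and $\Pi$ is any finite-valued random variable. Then
\[
\sum_{j<j'}\calD_{jj'}\le C\bar w^2\bigg\{m\,\Gamma(\nu,m)\sum_{j=1}^mI(Z_j;\Pi)+m^2\bigg\}.
\]
\end{lemma}

We first move the given protocol, which has at most $B$ players, to the Poisson model with $m=100B$ and $\nu=4\ell/k$. Each Poisson player writes one bit to say whether her total count is at least $\ell$. This total has some mean $\mu\ge2\ell$. By Chebyshev's inequality, it is smaller than $\ell$ with probability at most $\mu/(\mu/2+1)^2\le1/2$. A second application shows that fewer than $B$ players qualify with probability at most $25B/(49B)^2<1/20$, in which case we accept.

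Otherwise, the first $B$ qualifying players put their observations in random order, keep the first $\ell$, and run the given protocol. Conditionally on the totals, their inputs are i.i.d.\ from $\sfP_\theta$. The new protocol has cost at most $101B$ and satisfies the assumptions leading to \eqref{eq:necessary}.

Put $\Gamma=\Gamma(\nu,m)$. Lemma \ref{lem:poisson} with $\bar w=2\nu$, together with \eqref{eq:QR}--\eqref{eq:deficit}, gives $K_2^2\le C\nu^2(B^2\Gamma+Bk)$. Therefore,
\begin{equation}\label{eq:commkey}
B^2\Gamma+Bk\ge\frac{c\,k^2}{\ell^2\eps^4}.
\end{equation}
If $B\Gamma\le k$, this gives $B\ge ck/(\ell^2\eps^4)$, and \eqref{eq:comm} holds. We may thus assume that
\begin{equation}\label{eq:case}
B\Gamma>k,\qquad B^2\Gamma\ge\frac{c\,k^2}{\ell^2\eps^4}.
\end{equation}
Multiplying these inequalities and using $\Gamma\le C(k/\ell)\log k$, we find $B^3\ge ck/\log^2k$. Hence $\Lambda(m)\ge c\log k$, and both factors $\Lambda(\cdot)$ in \eqref{eq:Gamma} are at least $c\log(ek/\ell)$. Since $(\ell/k)\log^2(ek/\ell)$ is bounded, it follows that
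\[
\Gamma\le\frac{Ck\log k}{\ell\log^2(ek/\ell)}.
\]
Substituting this into the second inequality of \eqref{eq:case} proves \eqref{eq:comm}.

\subsection{Proof of the streaming bound}

We may assume $n<k/\eps^2$, since otherwise \eqref{eq:stream} is immediate. Choose a power of two $N$ with $50n\le N<100n$. Consider the Poisson model with $m=N$ and $\nu=1/k$, and call each $Y_j$ a \emph{block}.

Write out each block in a random order, the same in every pass, and run the algorithm on the first $n$ symbols of the concatenation. Accept if there are fewer than $n$ symbols. The total count has mean at least $25n$, so this has probability less than $1/20$ by Chebyshev's inequality. The simulation needs a position counter, which fits in $2S$ bits because $n<2^{2S}$. After fixing the coins, we have a deterministic $q$-pass algorithm that reads one block at a time and has $3S$ bits of memory.

For a dyadic interval $v\subseteq[N]$, let $C_v$ be the list of the $2q$ states with which the algorithm enters and leaves $v$. Let $A_v(C_v)$ be the set of values of $Y_v:=(Y_j)_{j\in v}$ that, in each pass, take the listed entry state to the listed exit state. Let $\calF_t$ be generated by the lists $C_v$ of the $2^t$ intervals of depth $t$. These $\sigma$-fields increase with $t$. The verdict is $\calF_0$-measurable, so \eqref{eq:necessary} applies with $\Pi=C_{[N]}$.

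Each atom of $\calF_t$ equals the product $\prod_vA_v(C_v)$ over the intervals of depth $t$. Indeed, any input in this product reproduces all the listed states, by induction along the run. Thus the $Y_v$ of depth $t$ are independent given $\calF_t$, and the conditional law of $Y_v$ depends only on $C_v$. In particular,
\begin{equation}\label{eq:cut}
I(Y_v;\calF_t)=I(Y_v;C_v)\le6qS\log2.
\end{equation}

For $v$ of depth $t$, define
\[
\Phi_v:=\sum_{j\in v}Z_j,\qquad Q_v:=\sum_{j<j'\in v}Z_j^\top WZ_{j'},\qquad V_v:=\inf_{b\in\R^k}\Var\big(Q_v+b^\top\Phi_v\mid\calF_t\big),
\]
where the infimum is taken on each atom. Let $u_v$ and $\Sigma_v$ be the mean and covariance of $\Phi_v$ given $\calF_t$. If $v$ has halves $v'$ and $v''$, then, up to an $\calF_{t+1}$-measurable term, $Q_v+b^\top\Phi_v$ equals
\[
(\Phi_{v'}-u_{v'})^\top W(\Phi_{v''}-u_{v''})+\big\{Q_{v'}+(b+Wu_{v''})^\top\Phi_{v'}\big\}+\big\{Q_{v''}+(b+Wu_{v'})^\top\Phi_{v''}\big\}.
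\]
The three summands are uncorrelated given $\calF_{t+1}$. Since further conditioning reduces variance on average,
\[
\E V_v\ge\E\tr(W\Sigma_{v'}W\Sigma_{v''})+\E V_{v'}+\E V_{v''}.
\]
We sum this over the intervals with $|v|\ge2$. Using $\Var(Q\mid\calF_0)\ge V_{[N]}$ and $\E Q^2=\sum_v|v'|^2\tr W^2$, we get
\begin{equation}\label{eq:tree}
\E\big(\E[Q\mid\calF_0]\big)^2\le\sum_{|v|\ge2}\Big\{|v'|^2\tr W^2-\E\tr(W\Sigma_{v'}W\Sigma_{v''})\Big\}.
\end{equation}

If $|v'|=a$, then $\Phi_{v'}/\sqrt a$ and $\Phi_{v''}/\sqrt a$ are the standardized data of a two-player Poisson model with $\nu=a/k$. By \eqref{eq:cut} and Lemma \ref{lem:poisson} with $\bar w=2/k$, the corresponding summand in \eqref{eq:tree} is at most $Ca^2k^{-2}qS\,\Gamma(a/k,2)$. There are $N/(2a)$ such intervals. Summing over the powers of two $a<N$ gives
\[
\E\big(\E[Q\mid\calF_0]\big)^2\le\frac{CqSN}{k^2}\sum_a\left\{a+\frac{k\log k}{\Lambda(k/a)}\right\}\le\frac{CqSN}{k^2}\big(N+k\log k\log\log k\big).
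\]
For the last step, the terms $1/\Lambda(k/a)$ with $a\le k\log k$ sum to at most $C\log\log k$, while $k\log k/\Lambda(k/a)\le a$ for larger $a$. The contribution $\E R^2\le2N/k$ is absorbed in the same bound. Now \eqref{eq:necessary} yields
\[
qS\,n\,(n+k\log k\log\log k)\ge ck^2/\eps^4,
\]
which implies \eqref{eq:stream}.

\subsection{Proof of the bound under local privacy}

We use the paired model and bound $K_1$. The scores $\phi_i:=\partial_{\theta_i}\log\sfP_\theta$ are centered, have disjoint supports, and satisfy
\[
\E\phi_i^2(X_j)=\frac{2}{k(1-\theta_i^2)}\le\frac3k.
\]
Put $Z_j:=(\sigma_i\phi_i(X_j))_{i\le d}$ and $u_j:=\E[Z_j\mid\Pi]$. Since $\sfP_\theta$ is affine in $\theta$, we have $T_{\theta,\sigma}=\sum_{j<j'}Z_j^\top Z_{j'}$. Conditional independence gives
\begin{equation}\label{eq:means}
\E[T_{\theta,\sigma}\mid\Pi]=\frac12\Big\|\sum_ju_j\Big\|_2^2-\frac12\sum_j\|u_j\|_2^2.
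\end{equation}
The left-hand side has mean zero, so the two nonnegative terms on the right have the same expectation. It follows that
\[
\E\big|\E[T_{\theta,\sigma}\mid\Pi]\big|\le\sum_j\E\|u_j\|_2^2.
\]
By privacy and Bayes' rule, the conditional law of $X_j$ given $\Pi$ has a density $g_j\in[e^{-\alpha},e^\alpha]$ with respect to $\sfP_\theta$. The $i$th coordinate of $u_j$ is $\sigma_i\int\phi_i(g_j-1)\,\mathrm d\sfP_\theta$. Bessel's inequality therefore gives
\[
\|u_j\|_2^2\le\frac3k\int(g_j-1)^2\,\mathrm d\sfP_\theta\le\frac3k(e^\alpha-1)^2\le\frac{9\alpha^2}k.
\]
Thus $K_1\le9m\alpha^2/k$, and \eqref{eq:necessary} implies \eqref{eq:ldp}. This completes the proof of Theorem \ref{thm:main}.

\section{Connections to de Bruijn's identity and two-party correlation bounds}

Lemma \ref{lem:interp} implies that, for every smooth convex $f$,
\[
\frac{\mathrm d}{\mathrm ds}\sum_\tau p_0(\tau)f\left(\frac{p_s(\tau)}{p_0(\tau)}\right)=\sum_\tau p_s(\tau)f'\left(\frac{p_s(\tau)}{p_0(\tau)}\right)\Delta_s(\tau).
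\]
When the whole Gaussian observation is available, one can integrate by parts in the observation. This gives the de Bruijn-type formulas of \cite{leema}, with their parameter $t$ equal to $\sqrt s$, in which posterior means appear through squared norms. A transcript has no spatial variable in which to integrate. Squared norms of posterior means arise instead from conditional independence, as in \eqref{eq:means}. The information constraint then plays the role that the radius of the mixing support plays in \cite{leema}.

For two players, \eqref{eq:logdet} says that $B$ bits carry Fisher information at most $2B\log2$ about the correlation of two Gaussian sequences, at correlation zero. This is the local form of a theorem of Hadar, Liu, Polyanskiy and Shayevitz \cite{hlps}, proved there through a symmetric strong data processing inequality. What Theorem \ref{thm:main} needs is that the bound grows only linearly in the number of players, together with an analogue for sparse counts.

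Two further ingredients have precedents in complexity theory. Integrating second derivatives along a Gaussian path underlies the Forrelation lower bound of Raz and Tal \cite{rt}; see also \cite{chlt,wu}, and \cite{gstw} for posterior mean martingales in two-party protocols. Revealing two players' coordinates in opposite orders, as we do in Appendix \ref{app:poisson}, is a device from direct-sum arguments \cite{bbcr}.

\begin{thebibliography}{99}
\small
\bibitem{acft} J. Acharya, C. L. Canonne, C. Freitag, and H. Tyagi. Test without trust: Optimal locally private distribution testing. \emph{AISTATS}, 2019.
\bibitem{aclst} J. Acharya, C. L. Canonne, Y. Liu, Z. Sun, and H. Tyagi. Interactive inference under information constraints. \emph{IEEE Trans. Inform. Theory}, 68, 2022.
\bibitem{act} J. Acharya, C. L. Canonne, and H. Tyagi. Distributed signal detection under communication constraints. \emph{COLT}, 2020.
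\bibitem{ajm} K. Amin, M. Joseph, and J. Mao. Pan-private uniformity testing. \emph{COLT}, 2020.
\bibitem{bbcr} B. Barak, M. Braverman, X. Chen, and A. Rao. How to compress interactive communication. \emph{SIAM J. Comput.}, 42, 2013.
\bibitem{bho} L. P. Barnes, Y. Han, and A. \"Ozg\"ur. Lower bounds for learning distributions under communication constraints via Fisher information. \emph{J. Mach. Learn. Res.}, 21, 2020.
\bibitem{bb} T. B. Berrett and C. Butucea. Locally private non-asymptotic testing of discrete distributions is faster using interactive mechanisms. \emph{NeurIPS}, 2020.
\bibitem{bgmnw} M. Braverman, A. Garg, T. Ma, H. L. Nguyen, and D. P. Woodruff. Communication lower bounds for statistical estimation problems via a distributed data processing inequality. \emph{STOC}, 2016.
\bibitem{cy} C. L. Canonne and J. Q. Yang. Simpler distribution testing with little memory. \emph{SOSA}, 2024.
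\bibitem{chlt} E. Chattopadhyay, P. Hatami, S. Lovett, and A. Tal. Pseudorandom generators from the second Fourier level and applications to AC0 with parity gates. \emph{ITCS}, 2019.
\bibitem{dgkr} I. Diakonikolas, T. Gouleakis, D. M. Kane, and S. Rao. Communication and memory efficient testing of discrete distributions. \emph{COLT}, 2019.
\bibitem{dinur} I. Dinur. On the streaming indistinguishability of a random permutation and a random function. \emph{EUROCRYPT}, 2020.
\bibitem{gstw} U. Girish, M. Sinha, A. Tal, and K. Wu. Fourier growth of communication protocols for XOR functions. \emph{FOCS}, 2023.
\bibitem{hlps} U. Hadar, J. Liu, Y. Polyanskiy, and O. Shayevitz. Communication complexity of estimating correlations. \emph{STOC}, 2019.
\bibitem{jmr} M. Joseph, J. Mao, and A. Roth. Exponential separations in local differential privacy. \emph{SODA}, 2020.
\bibitem{leema} J. Lee and C. Ma. Dimension-free comparison inequalities between $f$-divergences for Gaussian location mixtures. arXiv:2610.25070, 2026.
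\bibitem{paninski} L. Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Trans. Inform. Theory}, 54, 2008.
\bibitem{rt} R. Raz and A. Tal. Oracle separation of BQP and PH. \emph{STOC}, 2019.
\bibitem{svz} B. Szab\'o, L. Vuursteen, and H. van Zanten. Optimal high-dimensional and nonparametric distributed testing under communication constraints. \emph{Ann. Statist.}, 51, 2023.
\bibitem{vershynin} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{wu} X. Wu. A stochastic calculus approach to the oracle separation of BQP and PH. \emph{Theory of Computing}, 18, 2022.
\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:interp}}\label{app:interp}

\subsection{The derivative formula}

Let $F_\tau(\theta):=\bbP_\theta(\Pi=\tau)$. The Gaussian and Poisson models are smoothly parametrized exponential families, and $L_\theta$ is a polynomial in the paired model. Hence $F_\tau$ is smooth and can be differentiated under the integral sign. In particular,
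\[
\partial_{\theta_i}^2F_\tau(\theta)=\E_\theta\left[\one\{\Pi=\tau\}\,\partial_{\theta_i}^2L_\theta/L_\theta\right].
\]
Every derivative of $F_\tau$ is bounded. In the Gaussian model, it is at most the $L^1$ norm of the corresponding derivative of the Gaussian density, which does not depend on $\theta$. In the other models, the parameter set is compact.

Put $g(s,x):=F_\tau(\vartheta(s,x_1),\dots,\vartheta(s,x_d))$, so that $p_s(\tau)=\E g(s,\sqrt sG)$. Gaussian integration by parts gives
\[
\partial_sp_s(\tau)=\E\Big[\Big(\partial_s+\tfrac12\sum_i\partial_{x_i}^2\Big)g\,(s,\sqrt sG)\Big].
\]
Both choices of $\vartheta$ satisfy $\partial_s\vartheta+\frac12\partial_x^2\vartheta=0$, so the terms containing first derivatives of $F_\tau$ cancel. What remains is
\[
\partial_sp_s(\tau)=\frac12\E\sum_i\sigma_{s,i}^2\,\partial_{\theta_i}^2F_\tau(\Theta_s)=\E\left[\one\{\Pi=\tau\}\,T_{\Theta_s,\sigma_s}\right]=p_s(\tau)\Delta_s(\tau).
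\]
This derivative is continuous up to $s=0$ by dominated convergence.

The laws $\bbP_\theta$ are mutually absolutely continuous, so we can discard the values $\tau$ with $p_0(\tau)=0$ and assume $p_s>0$. Then
\[
\|\partial_sp_s\|_{\ell^1}=\|\Delta_s\|_{L^1(p_s)},\qquad \|\partial_s\sqrt{p_s}\|_{\ell^2}=\tfrac12\|\Delta_s\|_{L^2(p_s)}.
\]
Conditioning on $G$ as well as $\Pi$ and applying Jensen's inequality shows that $\|\Delta_s\|_{L^r(p_s)}\le K_r$. Integration in $s$ proves \eqref{eq:speed}.

\subsection{Separation from the null}

In the Gaussian model, the Chernoff bound gives
\[
\bbP(\|G\|_2^2\le\eta d)\le(\eta e^{1-\eta})^{d/2}\le\sqrt{e\eta},\qquad 0<\eta<1.
\]
Taking $\eta=1/1200$ shows that $\|\Theta_{s_*}\|_2\ge\rho$ with probability at least $19/20$.

For the other models, write $s=s_*\le1/9$ and $\eta=1/250$. On $|G_i|\le3$, the map $G_i\mapsto\Theta_{s,i}$ has derivative at least $\frac12e^{-1/2}\cos(1)\sqrt s\ge0.16\sqrt s$. The Gaussian density is at most $0.4$, so for every $a\in\R$,
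\[
\bbP\big(|\Theta_{s,i}-a|\le\eta\sqrt s\big)\le\bbP(|G_i|>3)+5\eta\le\tfrac1{40}.
\]
In the Poisson model, Markov's inequality shows that, with probability at least $19/20$, at least half of the $\lfloor k/2\rfloor\ge k/3$ differences $|\Theta_{s,2i-1}-\Theta_{s,2i}|$ exceed $\eta\sqrt s$. On this event,
\[
\|\sfP_{\Theta_s}-\sfU_k\|_1\ge\sum_{i\le k/2}\big|\sfP_{\Theta_s}(2i-1)-\sfP_{\Theta_s}(2i)\big|\ge\frac k6\cdot\frac{\eta\sqrt s}{3k/2}=\eps.
\]
In the paired model, the same argument applies to the $|\Theta_{s,i}|$. It gives $\|\sfP_{\Theta_s}-\sfU_k\|_1=\frac2k\sum_i|\Theta_{s,i}|\ge\eta\sqrt s/3\ge\eps$ with probability at least $19/20$. \qed

\section{Proof of Lemma \ref{lem:poisson}}\label{app:poisson}

\subsection{Two inequalities for a single count}

We write $\Gamma=\Gamma(\nu,m)$ and use the Huber function
\[
\psi_r(x):=\sup_{|t|\le r}\left(tx-\frac{t^2}2\right)=\begin{cases}x^2/2,&|x|\le r,\\ r|x|-r^2/2,&|x|>r.\end{cases}
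\]
It is nonnegative, convex, $r$-Lipschitz, and nondecreasing in $r$. The following lemma controls the first two posterior moments of one count. We use it in Appendix \ref{app:main} and prove it in Appendix \ref{app:analytic}.

\begin{lemma}\label{lem:single}
Let $\nu\ge1/k$, let $Y$ be Poisson with mean $\mu\in[\nu/2,3\nu/2]$, and put $Z=(Y-\mu)/\sqrt\mu$. For any discrete random variable $V$ on the same probability space,
\begin{align}
\E\big(\E[Z\mid V]\big)^2&\le C\big\{\Gamma\,I(Z;V)+1/k\big\},\label{eq:first}\\
\E\,\psi_{2m}\big(\E[Z^2\mid V]-1\big)&\le Cm\big\{\Gamma\,I(Z;V)+1/k\big\}.\label{eq:second}
\end{align}
\end{lemma}

\subsection{Proof of the covariance bound}\label{app:main}

\paragraph{Reduction to single coordinates.}
Define
\[
v_{ji}:=\E\big[\Var(Z_{ji}\mid\Pi,Z_{j,<i})\mid\Pi\big],\qquad v'_{ji}:=\E\big[\Var(Z_{ji}\mid\Pi,Z_{j,>i})\mid\Pi\big].
\]
Given $\Pi$, reveal the coordinates of $Z_j$ in increasing order, and let $A_i$ be the covariance of the $i$th increment of its Doob martingale. Then $\Sigma_j=\sum_iA_i$, the matrix $A_i$ is supported on rows and columns with index at least $i$, and $(A_i)_{ii}=v_{ji}$. Revealing $Z_{j'}$ in decreasing order gives $\Sigma_{j'}=\sum_iA'_i$, where $A'_i$ is supported on indices at most $i$ and $(A'_i)_{ii}=v'_{j'i}$.

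All these matrices are positive semidefinite, so every $\tr(WA_iWA'_{i'})$ is nonnegative. For $i=i'$, the two supports share only the entry $(i,i)$. Keeping these terms, we obtain
\begin{equation}\label{eq:triangular}
\calD_{jj'}\le\sum_iw_i^2\,\E\big[1-v_{ji}v'_{j'i}\big].
\end{equation}

Let $M_{ji}:=\E[Z_{ji}^2\mid\Pi]$, $a_{ji}:=M_{ji}-v_{ji}\ge0$, and $a'_{ji}:=M_{ji}-v'_{ji}\ge0$. Also let
\[
\kappa_{ji}:=I(Z_{ji};\Pi,Z_{j,<i})+I(Z_{ji};\Pi,Z_{j,>i}),\qquad \beta_{ji}:=\Gamma\kappa_{ji}+1/k.
\]
Independence of the coordinates and the chain rule give $\sum_i\kappa_{ji}=2I(Z_j;\Pi)$. We have $\E a_{ji}=\E(\E[Z_{ji}\mid\Pi,Z_{j,<i}])^2$, with the analogous identity for $a'_{ji}$, and $I(Z_{ji};\Pi)\le\kappa_{ji}$. Thus Lemma \ref{lem:single} implies
\begin{equation}\label{eq:inputs}
\E a_{ji}+\E a'_{ji}\le C\beta_{ji},\qquad \E\,\psi_{2m}(M_{ji}-1)\le Cm\beta_{ji}.
\end{equation}

\paragraph{A sum over players.}
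Fix $i$ and drop it from the notation. We claim that every nonempty proper subset $J\subset[m]$ satisfies
\begin{equation}\label{eq:huber}
\E\,\psi_m\Big(\sum_{j\in J}(M_j-1)\Big)\le\sum_{j\in J}\E\,\psi_{2m}(M_j-1).
\end{equation}
For $m=2$, the set $J$ is a singleton and the claim follows from $\psi_m\le\psi_{2m}$. For a protocol, consider
\[
\Psi(z):=\sum_{j\in J}\psi_{2m}(z_j)-\psi_m\Big(\sum_{j\in J}z_j\Big),\qquad z\in[-1,\infty)^J.
\]
Its gradient is Lipschitz. Along each line in direction $j$, its second derivative is almost everywhere
\[
\one\{|z_j|<2m\}-\one\Big\{\Big|\sum_{j'\in J}z_{j'}\Big|<m\Big\}.
\]
This is nonnegative, because the second condition forces $-1\le z_j<2m$. Hence $\Psi$ is convex in each variable separately.

As the bits are written, the vector with coordinates $\E[Z_{ji}^2\mid\text{board}]-1$ is a martingale started at zero. By the product structure of the posterior, each bit changes only the speaker's coordinate. Jensen's inequality at each step shows that the final expectation of $\Psi$ is at least $\Psi(0)=0$. This is \eqref{eq:huber}.

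\paragraph{Pairs across a partition.}
Put $J'=[m]\setminus J$, $x=\sum_{j\in J}(v_j-1)$, and $y=\sum_{j'\in J'}(v'_{j'}-1)$. Then $x,y\ge-m$, and
\[
\sum_{j\in J,\,j'\in J'}(1-v_jv'_{j'})=-|J'|\,x-|J|\,y-xy.
\]
Since $\E M_j=1$, we have $\E[-x]=\sum_J\E a_j$ and $\E[-y]=\sum_{J'}\E a'_{j'}$.

For the product term, we use $-xy\le\psi_m(x)+\psi_m(y)$. This is trivial if $xy\ge0$. If, say, $x<0<y$, it follows by taking $t=-x\in[0,m]$ in the definition of $\psi_m(y)$. The Lipschitz property also gives
\[
\psi_m(x)\le\psi_m\Big(\sum_{j\in J}(M_j-1)\Big)+m\sum_{j\in J}a_j,
\]
and likewise for $y$. Together with \eqref{eq:inputs} and \eqref{eq:huber}, and restoring the index $i$, these bounds show that
\[
\sum_{j\in J,\,j'\in J'}\E\big[1-v_{ji}v'_{j'i}\big]\le Cm\sum_{j=1}^m\beta_{ji}.
\]
Multiply by $w_i^2\le\bar w^2$ and sum over the $k$ coordinates. By \eqref{eq:triangular},
\[
\sum_{j\in J,\,j'\in J'}\calD_{jj'}\le C\bar w^2\Big\{m\Gamma\sum_jI(Z_j;\Pi)+m^2\Big\}.
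\]
This also holds when $J$ or $J'$ is empty. A uniformly random subset $J$ separates each pair with probability $1/2$, and $\calD_{jj'}$ is symmetric. Averaging over $J$ proves Lemma \ref{lem:poisson}. \qed

\subsection{Proof of Lemma \ref{lem:single}}\label{app:analytic}

Let $\gamma=C_1\Gamma$, where $C_1\ge16$ is a sufficiently large absolute constant. We construct a truncation $\bar Z=Z\one_E$, with $E$ an event determined by $Z$, such that
\begin{equation}\label{eq:regular}
\E(Z-\bar Z)^2\le C/k,\qquad \E\big[\bar Z^4e^{\bar Z^2/\gamma}\big]\le\gamma\min\{m,\gamma\}.
\end{equation}
In this construction, the constants $c$ and $C$ do not depend on $C_1$.

\paragraph{Truncation when $\nu\le1$.}
Put $\Lambda_0=\log(e/\nu)$, $\Lambda_1=\Lambda(\min\{m,1/\nu\})\le\Lambda_0$, and $y=\lceil(\log k)/\Lambda_0\rceil$. Take $E=\{Y\le y\}$. Since $\nu\ge1/k$, we have $\Lambda_0\le3\log k$ and $y\le4(\log k)/\Lambda_0$. Consequently,
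\begin{equation}\label{eq:gammalower}
\gamma\ge\frac{C_1y}{4\nu\Lambda_1}.
\end{equation}
On $\{Y=0\}$, we have $Z^2\le3/2$. For $r\ge1$, we have $Z^2\le2r^2/\nu$ on $\{Y=r\}$, and $\bbP(Y=r)\le(3\nu/2)^r/r!$. It follows that
\[
\E(Z-\bar Z)^2\le\sum_{r>y}\frac{2r^2(3/2)^re^{r-1}}{r!}\Big(\frac\nu e\Big)^{r-1}\le C\Big(\frac\nu e\Big)^y\le\frac Ck.
\]
For $1\le r\le y$, \eqref{eq:gammalower} gives $Z^2/\gamma\le r\Lambda_1/2$ on $\{Y=r\}$. Since $\nu e^{\Lambda_1/2}\le\sqrt e$,
\[
\E\big[\bar Z^4e^{\bar Z^2/\gamma}\big]\le C+\frac4{\nu^2}\sum_{r\ge1}\frac{r^4}{r!}\Big(\frac32\nu e^{\Lambda_1/2}\Big)^r\le\frac{Ce^{\Lambda_1/2}}\nu.
\]
On the other hand, \eqref{eq:gammalower} implies $\min\{m,\gamma\}\ge\min\{m,1/\nu\}/\Lambda_1=e^{\Lambda_1-1}/\Lambda_1$. Hence
\[
\gamma\min\{m,\gamma\}\ge\frac{C_1e^{\Lambda_1-1}}{4\nu\Lambda_1^2}\ge\frac{c\,C_1e^{\Lambda_1/2}}\nu,
\]
and \eqref{eq:regular} holds for large $C_1$.

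\paragraph{Truncation when $\nu>1$.}
Now $\gamma=C_1(1+(\log k)/\nu)$ and $\mu\ge1/2$. Bernstein's inequality for the Poisson law reads
\[
\bbP(|Z|\ge x)\le2\exp\left\{-\frac{x^2}{2(1+x/\sqrt\mu)}\right\},
\]
and in particular $\E Z^8\le C$. Take $E=\{|Z|\le z\}$ with $z=\sqrt{8\log k}+8(\log k)/\sqrt\mu$. Then $\bbP(E^c)\le2/k^2$, and the Cauchy--Schwarz inequality gives the first part of \eqref{eq:regular}.

For large $C_1$, we have $1+z/\sqrt\mu\le\gamma/8$. Thus $\bbP(\bar Z^2\ge u)\le2e^{-4u/\gamma}$ for all $u\ge0$, which gives $\E e^{2\bar Z^2/\gamma}\le3$. Applying Cauchy--Schwarz again, we get $\E[\bar Z^4e^{\bar Z^2/\gamma}]\le C\le\gamma$, as required.

\paragraph{From truncation to information.}
Let $\lambda_0$ be the law of $Z$ and $\lambda$ its conditional law given $V$, so that $\E\,\KL(\lambda\|\lambda_0)=I(Z;V)$. We use the Donsker--Varadhan inequality
\begin{equation}\label{eq:dv}
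\E_\lambda g\le\KL(\lambda\|\lambda_0)+\log\E e^{g},
\end{equation}
valid for every bounded function $g$ of $Z$.

By $e^x\le1+x+\frac12x^2e^{|x|}$ and \eqref{eq:regular}, we have $\E e^{\bar Z^2/\gamma}\le1+1/\gamma+1/2\le2$. The standard characterization of subgaussian variables \cite[Proposition 2.5.2 and Lemma 2.6.8]{vershynin} then gives $\log\E e^{t(\bar Z-\E\bar Z)}\le C\gamma t^2$ for all $t\in\R$. Applying \eqref{eq:dv} and optimizing over $t$ yields
\[
(\E_\lambda\bar Z-\E\bar Z)^2\le C\gamma\,\KL(\lambda\|\lambda_0).
\]
The conditional mean of $Z-\bar Z$ has variance at most $C/k$. Since $\E Z=0$, averaging over $V$ proves \eqref{eq:first}.

Finally, put $U=\bar Z^2$. For $|t|\le2m$ and $u=t/(2m\gamma)$, we have $|u|\le1/\gamma$, so \eqref{eq:regular} gives
\[
\log\E e^{uU}\le u\,\E U+\frac{u^2}2\E\big[U^2e^{U/\gamma}\big]\le u\,\E U+\frac{u^2m\gamma}2.
\]
By \eqref{eq:dv}, $t(\E_\lambda U-\E U)\le2m\gamma\,\KL(\lambda\|\lambda_0)+t^2/4$. Subtracting $t^2/2$ and taking the supremum over $|t|\le2m$, we find
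\[
\psi_{2m}(\E_\lambda U-\E U)\le2m\gamma\,\KL(\lambda\|\lambda_0).
\]
The remainder $Z^2-U=(Z-\bar Z)^2$ is nonnegative with mean at most $C/k$, so its centered conditional mean has $L^1$ norm at most $2C/k$. As $\psi_{2m}$ is $2m$-Lipschitz, averaging over $V$ proves \eqref{eq:second}. \qed

\end{document}
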